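\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,mathtools,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\B}{\mathrm B}

\title[Convergence in law of the maximum of the critical polymer]{Convergence in Law of the Maximum of the Two-Dimensional Directed Polymer in the Critical Window}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mathfrak M_N$ be the largest log-partition function of the two-dimensional directed polymer of length $N$, over starting points $|x|_\infty\le\sqrt N$. For a Gaussian environment in the critical window, Cosco, Nakajima and Zeitouni showed that $\mathfrak M_N\sim2\sqrt{2\log N}$. We prove, for every environment with all exponential moments, that
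$$\mathfrak M_N-2\sqrt{2\log N}-\big(2\log\tfrac43-\tfrac12\big)\log\log N$$
converges in law. The limit is a non-degenerate functional of the critical 2d stochastic heat flow. In the subcritical and quasicritical regimes we determine $\mathfrak M_N$ up to $o(1)$.
\end{abstract}
\maketitle

\section{Main result}
The \emph{environment} is an i.i.d.\ family $\{\omega(n,x):n\ge1,\ x\in\Z^2\}$ with law $\Pbb$, such that $\E\omega=0$, $\E\omega^2=1$ and $\E e^{a|\omega|}<\infty$ for all $a>0$. For $\beta=\beta_N>0$, put
\[
\xi(n,x):=\frac{e^{\beta\omega(n,x)}}{\E e^{\beta\omega}}-1,\qquad\sigma^2=\sigma_N^2:=\E\xi^2 .
\]
Under $\mathrm P_x$, let $S$ be the simple random walk on $\Z^2$ started at $x$. We study
\[
Z_N(x):=\mathrm E_x\Big[\prod_{n=1}^N(1+\xi(n,S_n))\Big],\qquad
\mathfrak M_N:=\max_{x\in\B}\log Z_N(x),\qquad \B:=[-\sqrt N,\sqrt N]^2\cap\Z^2 .
\]
Let $R_N:=\sum_{n=1}^N\mathrm P_0(S_{2n}=0)$, and recall that $\pi R_N-\log N$ converges. The critical window is
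\begin{equation}\label{eq:window}
\sigma_N^2=\frac1{R_N}\Big(1+\frac{\vartheta+o(1)}{\log N}\Big),\qquad\vartheta\in\R .
\end{equation}
(The Gaussian polymer with $\beta_N^2=(1-\vartheta'/\log N)/R_N$, treated in \cite{CNZ26}, has $\vartheta=\pi/2-\vartheta'$.)

The centering is given by the function
\[
\m(v):=2\sqrt{2v}+\kappa\log v,\qquad\kappa:=2\log\tfrac43-\tfrac12=0.0753\ldots
\]
To describe the limit, let $\mathscr Z^1,\mathscr Z^2$ be independent copies of the critical 2d stochastic heat flow with parameter $\vartheta$, normalized as in \cite{CSZ23}. There is one copy for each parity class of $\Z^2$. Set
\[
\mathscr U^i_\varepsilon(x):=\frac2{\pi\varepsilon}\int_{\R^2}e^{-|x-y|^2/\varepsilon}\,\mathscr Z^i_{\varepsilon,1}(dy,\R^2),\qquad 0<\varepsilon<1 .
\]

\begin{theorem}\label{thm:critical}
Assume \eqref{eq:window}. Then
\[
\mathfrak M_N-2\sqrt{2\log N}-\kappa\log\log N\xrightarrow[N\to\infty]{\ \mathrm{law}\ }\mathfrak M^\vartheta,
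\]
where the real random variable $\mathfrak M^\vartheta$ is the limit in probability
\[
\mathfrak M^\vartheta:=\lim_{\varepsilon\downarrow0}\Big(\max_{i=1,2}\ \max_{x\in[-1,1]^2}\log\mathscr U^i_\varepsilon(x)-\m\big(\log\tfrac1\varepsilon\big)\Big).
\]
Moreover, $\Pbb(\mathfrak M^\vartheta>y)>0$ and $\Pbb(\mathfrak M^\vartheta<-y)\le Ce^{-cy^2}$ for all $y>0$.
\end{theorem}

Below the critical window the fluctuations vanish.

\begin{theorem}\label{thm:sub}
Assume that $J_N:=\pi\sigma_N^{-2}-\log N\to\infty$ and $J_N=O(\log N)$. Then, for large $N$,
\[
\E\big|\exp\big(\mathfrak M_N-\m(J_N+\log N)+\m(J_N)\big)-1\big|\le CJ_N^{-1/6}\log J_N .
\]
In particular, if $\sigma_N^2=\hat\beta^2/R_N$ with $\hat\beta\in(0,1)$, then
\[
\mathfrak M_N-\frac{2\sqrt2}{\hat\beta}\Big(1-\sqrt{1-\hat\beta^2}\Big)\sqrt{\log N}\xrightarrow[N\to\infty]{\Pbb}\kappa\log\frac1{1-\hat\beta^2}.
\]
\end{theorem}

\subsection{Motivation and previous results}
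Caravenna, Sun and Zygouras found the transition at $\hat\beta=1$ in \cite{CSZ17}, and constructed the stochastic heat flow as the scaling limit of the partition functions in the critical window in \cite{CSZ23}. The quasicritical regime $1\ll J_N\ll\log N$ was introduced in \cite{CCR}.

The study of $\mathfrak M_N$ is due to Cosco, Nakajima and Zeitouni. For a Gaussian environment they determined it up to $o(\sqrt{\log N})$, first in the subcritical regime \cite{CNZ25} and then in the critical window \cite{CNZ26}. Theorems~\ref{thm:critical} and~\ref{thm:sub} sharpen these two results. The picture in \cite{CNZ25} is that of a branching random walk with decreasing variance, as in \cite{FZ,Mal,MZ}. Xie \cite{Xie} proved tightness of the recentered maximum for the corresponding log-log correlated Gaussian field. If $Z_N$ were the normalized exponential of that field, one would get $\kappa=-\frac12$. The additional term $2\log\frac43$ is a non-Gaussian effect, and it changes the sign of the correction.

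The input needed here is an estimate of moments of order $q\asymp\sqrt{\log N}$. The leading term of their logarithm was found in \cite{CZ1,CZ2,CN}, with upper bounds valid below a threshold on $q$. We need the next term, and we need it on both sides of that threshold. For the heat flow, see \cite{LX} for moments of fixed order, \cite{LW} for their growth, and \cite{GT} for typical values. We prove the estimate we need by a martingale argument that starts from second moments only.

Several ideas are borrowed. Moments whose order depends on the scale, and the comparison with a branching structure, are used in \cite{CNZ25,CNZ26}. Turning off the noise on short intervals to decouple scales appears in \cite{DG}. The second moment method in a strip of cube-root width is that of \cite{FZ,Mal}, and the $(1+\nu)$-moment bound in Section~\ref{sec:LB} is modelled on \cite{KP}. Lemma~\ref{lem:incr} is in the spirit of the stochastic sewing lemma \cite{Le}. Gaussian convexity was applied to lower tails in this model in \cite{LX}.

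\subsection{Notation}
Times are nonnegative integers. Let $p_n(x):=\mathrm P_0(S_n=x)$ and $P_nf:=p_n*f$. Let $\G_n$ be the $\sigma$-field generated by the environment at times \emph{larger} than $n$. Given a terminal time $T$ and a $\G_T$-measurable field $u_T\ge0$, define for earlier times
\begin{equation}\label{eq:she}
u_{n-1}:=P_1\big[(1+\xi(n,\cdot))u_n\big],\qquad U_n:=P_nu_n .
\end{equation}
For fixed $d\in\Z$ and $y$, the process $P_{n-d}u_n(y)$ is a martingale as $n$ decreases. Unless stated otherwise, $T=N$ and $u_N\equiv1$, so that $U_n=\E[Z_N\mid\G_n]$ and $U_0=Z_N$. Put
\begin{gather*}
j(t):=\pi\sigma^{-2}-\log(t+1),\qquad\m_t:=\m(j(t)),\\
Q_t:=e^{-\m_t}\max_{\B}U_t,\qquad\eta(v):=v^{-1/6}\log v .
\end{gather*}
In the critical window, $j(t)=\log\frac N{t+1}+O(1)$. Finally, for $s\le t$ and real $q$, set
\begin{equation}\label{eq:Lambda}
\begin{aligned}
\Lambda_q(s,t)&:=\int_{j(t)}^{j(s)}\Big(\frac{q(q-1)}{2v}+\frac{q^3}{v^2}\log\frac43\Big)dv,\\
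\Theta_q(s,t)&:=j(s)-j(t)+\Lambda_q(s,t)-q(\m_s-\m_t).
\end{aligned}
\end{equation}

\subsection{Structure of the paper}
We first describe the argument informally. The field $U_t$ is smooth at scale $\sqrt t$. When $t$ decreases to $s$, each box of side $\sqrt t$ splits into $e^{j(s)-j(t)}$ smaller boxes, and the $q$-th moment of $U$ gains a factor $e^{\Lambda_q(s,t)}$. The cubic term in $\Lambda_q$ arises because tilting by $U_t(x)^q$ makes $u_t$ larger near $x$, which increases the rate at which $U_t(x)$ gains variance. The best first moment bound at scale $j$ uses $q\approx\sqrt{2j}$, and it gives the speed $\m'(j)$.

We apply this on blocks of $j^{2/3}$ scales. Each block costs $O(j^{-1/2}\log j)$ in $\log Z_N$, and these errors are summable. Hence the fine scales contribute a deterministic amount, and the randomness of $\mathfrak M_N$ comes from macroscopic times.

Section~\ref{sec:prelim} contains preliminaries. In Section~\ref{sec:UB} we state the moment estimate, Proposition~\ref{prop:moment}, and deduce the upper bound. The estimate is proved in Section~\ref{sec:moment}. Section~\ref{sec:LB} gives the lower bound. It is only needed in expectation, because the upper bound is accurate to a factor $1+o(1)$. The theorems are proved in Section~\ref{sec:end}.

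\subsection{Conventions}
Constants $c,C$ may depend on the law of $\omega$ and on $\vartheta$, but not on $N$, $\beta$ or the times involved. The constant $J_0$ is large and is increased finitely many times. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable and $|\cdot|$ for the Euclidean norm. A point $x$ \emph{has the parity of} $n$ if $x_1+x_2+n$ is even. Under the hypotheses of either theorem, $j(N)\ge-C$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Random walk and martingale estimates}
We use the standard bounds \cite[Chapter~2]{LL}
\begin{equation}\label{eq:lclt}
p_n(x)\le\frac C{n+1}e^{-c|x|^2/(n+1)},\qquad
p_n(x)=\frac2{\pi n}\exp\Big(-\frac{|x|^2}n+O\Big(\frac1n+\frac{|x|^4}{n^3}\Big)\Big),
\end{equation}
the second for $|x|\le n/4$ with the parity of $n\ge1$. They imply, for $|k|\le n/2$ and $|z|\le\sqrt n$ with the parity of $k$,
\begin{equation}\label{eq:grad}
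|p_{n+k}(x+z)-p_n(x)|\le\frac Cn\Big(\frac{|k|}n+\frac{|z|+1}{\sqrt n}\Big)e^{-c|x|^2/n}.
\end{equation}

For martingale differences $(d_k)$ with respect to a filtration $(\mathcal F_k)$ and $q\ge2$, the Burkholder--Rosenthal inequality of Pinelis \cite[Theorem~4.1]{Pin} gives, with an absolute constant $C$,
\begin{equation}\label{eq:ros}
\Big\|\sum_kd_k\Big\|_q\le C\sqrt q\Big(\sum_k\big\|\E[d_k^2\mid\mathcal F_{k-1}]\big\|_{q/2}\Big)^{1/2}+Cq\Big(\sum_k\|d_k\|_q^q\Big)^{1/q}.
\end{equation}
The right side is at most $Cq(\sum_k\|d_k\|_q^2)^{1/2}$.

\subsection{Second moments}
Define the renewal kernel of \cite{CSZ19} by $G_0:=\delta_0$ and $G_k:=\sigma^2\sum_{l=1}^kp_l^2*G_{k-l}$. Put $g(a):=\sigma^2\sum_{k\le a}\sum_zG_k(z)$.

\begin{lemma}\label{lem:second}
{\rm(i)} If $j(a)\ge J_0$, then $g(a)=\pi/j(a)+O(j(a)^{-2})$.

{\rm(ii)} For all $k$, $\sum_zG_k(z)e^{3|z|/\sqrt{k+1}}\le C\sum_zG_k(z)$.

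{\rm(iii)} Let $h_i=p_{i-d}(\cdot-y)$ and $h_i'=p_{i-d'}(\cdot-y)$, with $d,d'\le m-\tau$. Let $\Delta,\Delta'$ be the increments of the martingales $\sum_zh_i(z)u_i(z)$ and $\sum_zh'_i(z)u_i(z)$ from time $m$ to time $m-\tau$. Then
\[
\E[\Delta\Delta'\mid\G_m]=\sum_{r=0}^{\tau-1}\sum_zH_r(z)\,(P_ru_m(z))^2,\qquad H_r:=\sigma^2\sum_{k=0}^{\tau-1-r}G_k*(h_{m-r-k}h'_{m-r-k}).
\]
\end{lemma}
\begin{proof}
(i) The case $a=0$ is exact. For $a\ge1$, let $T_i$ be i.i.d.\ with $\mathrm P(T_1=l)=p_{2l}(0)/R_a$ for $1\le l\le a$. Then
\[
g(a)=\sigma^2\sum_{n\ge0}(\sigma^2R_a)^n\,\mathrm P(T_1+\dots+T_n\le a).
\]
By Markov's inequality the probability lies in $[1-Cn/R_a,1]$. So $\hat g-C\hat g^2\le g(a)\le\hat g$, where $\hat g=(\sigma^{-2}-R_a)^{-1}=\pi/(j(a)+O(1))$.

(ii) The law $p_l^2/p_{2l}(0)$ is symmetric and at most $Cp_l$, so its Laplace transform at $\theta\in\R^2$ is at most $e^{Cl|\theta|^2}$. The normalized $G_k$ is a mixture of convolutions of such laws with total time $k$. Its Laplace transform is therefore at most $e^{Ck|\theta|^2}$.

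(iii) By \eqref{eq:she}, $\Delta=\sum_{m-\tau<i\le m}\sum_zh_i(z)u_i(z)\xi(i,z)$. The left side thus equals $\sigma^2\sum_{i,z}h_i(z)h'_i(z)f_i(z)$, where $f_i:=\E[u_i^2\mid\G_m]$. In the same way, $f_i=(P_{m-i}u_m)^2+\sigma^2\sum_{l=1}^{m-i}p_l^2*f_{i+l}$. Iteration gives $f_i=\sum_{k=0}^{m-i}G_k*(P_{m-i-k}u_m)^2$.
\end{proof}

\subsection{Two elementary lemmas}
\begin{lemma}\label{lem:theta}
Let $j\ge J_0$, $q=(1+\lambda)\sqrt{2j}$ with $|\lambda|\le\frac14$, and $j\le j(t)\le j(s)\le j+2j^{2/3}$. Then
\[
\Theta_q(s,t)=\lambda^2\big(j(s)-j(t)\big)+O(1+|\lambda|j^{1/3}).
\]
\end{lemma}
\begin{proof}
By the choice of $\kappa$, $\Theta_q(s,t)$ is the integral over $[j(t),j(s)]$ of
\[
\Big(1-\frac q{\sqrt{2v}}\Big)^2+\frac qv\Big(\frac{q^2}v-2\Big)\log\frac43 .
\]
On this interval, $q/\sqrt{2v}=1+\lambda+O(j^{-1/3})$.
\end{proof}

\begin{lemma}\label{lem:box}
If $F\ge0$ is an integrable stationary field on $\Z^2$ and $\B'\supset\B$ is a box, then $\E\max_{\B'}F\le\frac{|\B'|}{|\B|}\E\max_{\B}F$.
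\end{lemma}
\begin{proof}
For an interval $I$, let $f(a):=\E\max_{[1,a]\times I}F$, with $f(0)=0$. By stationarity, $f(a+1)-f(a)=\E(\max_{\{0\}\times I}F-\max_{[1,a]\times I}F)_+$, which is nonincreasing in $a$. Hence $f(a)/a$ is nonincreasing. Apply this in each coordinate.
\end{proof}

\section{Proof of the upper bound}\label{sec:UB}
\subsection{The moment estimate}
The field $u_t$ is rough, so we measure it at all scales. Let $K$ be a large constant, fixed in Section~\ref{subsec:reg}, and put $\alpha_t:=K/\sqrt{j(t)}$. For $f\ge0$, define
\[
\M_tf(x):=\sup_{0\le r\le t,\ y\in\Z^2}\Big(\frac{r+1}{t+1}\Big)^{2\alpha_t}e^{-\alpha_t|y-x|/\sqrt{t+1}}\,P_rf(y).
\]
Define $\M_t^*$ in the same way, with the power $2\alpha_t$ replaced by $\frac32\alpha_t$. Then $P_tf\le\M_tf\le\M_t^*f$, and
\begin{equation}\label{eq:slow}
\M_tf(x')\le e^{\alpha_t}\M_tf(x)\qquad\text{if }|x-x'|\le\sqrt{t+1}.
\end{equation}
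The next proposition is proved in Section~\ref{sec:moment}.

\begin{proposition}\label{prop:moment}
Let $j=j(t)\ge J_0$ and $\sqrt j\le q\le4\sqrt j$. Let $u_t\ge0$ be a $\G_t$-measurable field such that, for some $x\in\Z^2$ and $A>0$,
\begin{equation}\label{eq:hyp}
\|P_ru_t(y)\|_q\le A\Big(\frac{t+1}{r+1}\Big)^{2\alpha_t}e^{\alpha_t|y-x|/\sqrt{t+1}}\qquad(0\le r\le t,\ y\in\Z^2).
\end{equation}
In {\rm(a)} and {\rm(b)}, let $s$ satisfy $\log4\le j(s)-j\le2j^{2/3}$.
\begin{enumerate}
\item[(a)] $\E[\M_s^*u_s(x)^q]\le j^Ce^{\Lambda_q(s,t)}A^q$.
\item[(b)] If $u_t\equiv1$, then $\E[U_s(x)^q]\ge j^{-C}e^{\Lambda_q(s,t)}$.
\item[(c)] If $t/2\le n\le t$ and $r\le n$, then $\|P_ru_n(x)\|_q\le2A\big(\frac{t+1}{r+1}\big)^{2\alpha_t}$.
\end{enumerate}
\end{proposition}

Conditioning on $\G_t$ makes $u_t$ deterministic, so (a) yields
\begin{equation}\label{eq:cond}
\E[\M_s^*u_s(x)^q\mid\G_t]\le j^Ce^{\Lambda_q(s,t)}\,\M_tu_t(x)^q .
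\end{equation}

\subsection{Iteration over scales}
Call $N\ge t_0>t_1>\dots>t_L=0$ \emph{admissible} if the numbers $j_k:=j(t_k)$ satisfy $j_0\ge J_0$ and $\frac12j_k^{2/3}\le j_{k+1}-j_k\le2j_k^{2/3}$. Given such a sequence, let $q_k:=\sqrt{2j_k}$, and let $\Gamma_k$ be a maximal $\sqrt{t_k+1}$-separated subset of $\B$. Put
\[
\cN_k:=e^{-\m_{t_k}}\|\M_{t_k}u_{t_k}\|_{\ell^{q_k}(\Gamma_k)},\qquad
\cN_k^*:=e^{-\m_{t_k}}\|\M^*_{t_k}u_{t_k}\|_{\ell^{q_{k-1}}(\Gamma_k)}\quad(k\ge1).
\]
Then $\cN_k\le\cN_k^*$, and $Q_{t_k}\le e^{\alpha_{t_k}}\cN_k$ by \eqref{eq:slow}.

\begin{proposition}\label{prop:upper}
For an admissible sequence and $0\le k<l\le L$,
\begin{align}
\E[(\cN_{k+1}^*)^{q_k}\mid\G_{t_k}]&\le j_k^C\,\cN_k^{q_k},\label{eq:up1}\\
\E[\cN_l^{q_k}\mid\G_{t_k}]^{1/q_k}&\le(1+C\eta(j_k))\,\cN_k,\label{eq:up2}\\
\E[(Q_{t_l}-\cN_k)_+\mid\G_{t_k}]&\le C\eta(j_k)\,\cN_k .\label{eq:up3}
\end{align}
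\end{proposition}
\begin{proof}
Assign to each point of $\Gamma_{k+1}$ a point of $\Gamma_k$ within distance $\sqrt{t_k+1}$. Each point of $\Gamma_k$ is used at most $Ce^{j_{k+1}-j_k}$ times. By \eqref{eq:cond} and \eqref{eq:slow}, the left side of \eqref{eq:up1} is at most $j_k^C\exp(\Theta_{q_k}(t_{k+1},t_k))\cN_k^{q_k}$. Lemma~\ref{lem:theta} with $\lambda=0$ gives \eqref{eq:up1}.

Since $q_k\le q_i$ for $i\ge k$, Jensen's inequality lets us iterate \eqref{eq:up1}. This gives \eqref{eq:up2}, because $\sum_{i\ge k}q_i^{-1}\log j_i\le C\eta(j_k)$.

For \eqref{eq:up3}, use $(y-a)_+\le\frac aq(y/a)^q$ with $q=q_k$, $y=Q_{t_l}$ and $a=(1+C\eta(j_k))\cN_k$.
\end{proof}

\section{Proof of Proposition~\ref{prop:moment}: Moments over one block}\label{sec:moment}
We may assume that \eqref{eq:hyp} holds with $x=0$ and $A=1$. Write $\alpha=\alpha_t$, $\Lambda=\Lambda_q$ and $\varphi(y):=e^{\alpha|y|/\sqrt{t+1}}$. Until $K$ is fixed, the constants $C$ do not depend on $K$. We take $J_0$ large in terms of $K$, so that in particular $j^{100\alpha}\le2$. Note that $K\le\alpha q\le4K$, and that $j(a)\ge j$ for $a\le t$.

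Since $\sigma^2\le\pi/j$ and $\sigma\sim\beta$ as $\beta\to0$, we have $q\beta\le8$. Also $1+\xi\le e^{\beta\omega}$ and $|\xi|\le C\beta e^{|\omega|}$. Therefore
\begin{equation}\label{eq:xi}
\|\xi\|_q\le C,\qquad\E[\xi^2(1+\xi_+)^q]\le C/j .
\end{equation}

\subsection{Martingale increments}
The first lemma controls the $L^q$ norm of an increment through conditional variances.

\begin{lemma}\label{lem:incr}
Let $2\le2\tau\le\rho\le m\le t$ and $\Delta:=P_{\rho-\tau}u_{m-\tau}(y)-P_\rho u_m(y)$. Suppose that
\[
\|P_ru_i(z)\|_q\le a\Big(\frac\rho{r+1}\Big)^{2\alpha}e^{|z-y|/\sqrt\rho}\qquad(m-\tau<i\le m,\ 0\le r<\tau,\ z\in\Z^2).
\]
Put $v(\tau):=a(\tau/\rho)^{1/2-2\alpha}$. Then
\[
\big\|\E[\Delta^2\mid\G_m]\big\|_{q/2}\le Cv(\tau)^2/j,\qquad\|\Delta\|_q\le Cq\,v(\tau).
\]
If $\tau\ge j^3$, then $\|\Delta\|_q\le Cj^{-1/4}v(\tau)$.
\end{lemma}
\begin{proof}
For a subinterval $I=(m'-\tau',m']$ of $(m-\tau,m]$, let $\Delta_I$ be the increment of the same martingale over $I$. Its kernels $h_i=p_{\rho-m+i}(\cdot-y)$ satisfy $\sum_zh_i(z)^2e^{2|z-y|/\sqrt\rho}\le C/\rho$. By Lemma~\ref{lem:second} and Minkowski's inequality,
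\begin{equation}\label{eq:var}
\big\|\E[\Delta_I^2\mid\G_{m'}]\big\|_{q/2}\le\frac{Ca^2}{j\rho}\sum_{r<\tau'}\Big(\frac\rho{r+1}\Big)^{4\alpha}\le\frac Cj\,v(\tau')^2 .
\end{equation}

Let $M:=\lfloor j^3\rfloor$. If $\tau'<M$, apply \eqref{eq:ros} to the differences $h_i(z)u_i(z)\xi(i,z)$, revealed one site at a time. With \eqref{eq:xi}, this gives $\|\Delta_I\|_q\le Cqa\rho^{2\alpha}\sqrt{\tau'/\rho}\le Cq\,v(\tau')$.

Let $D<\infty$ be the maximum of $\|\Delta_I\|_q/v(\tau')$ over the subintervals with $\tau'\ge M$, if there are any. Split such an interval into $M$ pieces of length at most $2\tau'/M$, and apply \eqref{eq:ros} and \eqref{eq:var} to the pieces. We get
\[
D\le C\sqrt{q/j}\,M^{2\alpha}+CqM^{1/q-1/2+2\alpha}(D+q)\le Cj^{-1/4}+Cj^{-1}D .
\]
Hence $D\le Cj^{-1/4}$.
\end{proof}

We also record a smoothing estimate. Let $k=\lfloor m/2\rfloor$, and suppose that $\|P_ku_m(z')\|_q\le Be^{|z'-y|/\sqrt m}$ for all $z'$. Writing $P_{m-a}=P_{m-a-k}P_k$ and using \eqref{eq:grad}, we obtain
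\begin{equation}\label{eq:smooth}
\|P_{m-a}u_m(y+z)-U_m(y)\|_q\le CB\Big(\frac am+\frac{|z|+1}{\sqrt m}\Big)
\end{equation}
for $0\le a\le m/4$ and $|z|\le\sqrt m/2$ with the parity of $a$.

\subsection{Regularity at small scales}\label{subsec:reg}
Put $b_n:=1\vee\sup_y\|U_n(y)\|_q/\varphi(y)$ for $n\le t$, and $b_n:=1$ for $n>t$. These numbers are finite and nonincreasing in $n$, and $b_t=1$. Let $n^+:=\lceil j^4\rceil(n+1)$.

\begin{lemma}\label{lem:reg}
If $K$ is large enough, then for $0\le r\le n\le t$ and $y\in\Z^2$,
\[
\|P_ru_n(y)\|_q\le b_{n^+}\Big(\frac{j^5(n+1)}{r+1}\cdot\frac{t+1}{r+t-n+1}\Big)^\alpha\varphi(y).
\]
In particular, $b_n\le j^{5\alpha}b_{n^+}$.
\end{lemma}
\begin{proof}
We use downward induction on $n$. The case $n=t$ follows from \eqref{eq:hyp}. Fix $n<t$, $r$ and $y$, and let $m:=n^+\wedge t$. For $n\le i\le m$, put
\[
\rho_i:=r+i-n,\qquad X_i:=P_{\rho_i}u_i(y),\qquad a_i:=b_{n^+}\Big(\frac{j^{9/2}(n+1)}{\rho_i+1}\cdot\frac{t+1}{r+t-n+1}\Big)^\alpha\varphi(y).
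\]
It suffices to show that $\|X_n\|_q\le(1+Cj^{-4})a_n$, since $j^{\alpha/2}\ge1+\alpha$.

\emph{Step 1: $\|X_m\|_q\le a_m$.} If $m=t$, this follows from \eqref{eq:hyp}, as $t+1\le j^{9/2}(n+1)$. If $m=n^+<t$, the induction hypothesis at time $m$ allows us to apply \eqref{eq:smooth} with $B=Cb_m\varphi(y)$. We compare $X_m$ with $U_m(y')$, where $|y'-y|\le1$ and $y'-y$ has the parity of $n-r$. This gives $\|X_m\|_q\le(1+Cj^{-2})b_m\varphi(y)\le a_m$.

\emph{Step 2: descent.} Suppose that $\|X_i\|_q\le a_i$ for some $n<i\le m$. For $n<i'\le i$ and $r'\le i'\wedge\rho_i$, the induction hypothesis gives
\begin{equation}\label{eq:IH}
\|P_{r'}u_{i'}(z)\|_q\le2a_i\Big(\frac{\rho_i}{r'+1}\Big)^{2\alpha}e^{|z-y|/\sqrt{\rho_i}} .
\end{equation}
Here we used $i'+1\le j^5(n+1)$ and $\frac{r+t-n+1}{r'+t-i'+1}\le\frac{\rho_i+1+t-i}{r'+1+t-i}\le\frac{\rho_i+1}{r'+1}$.

Assume first that $\rho_i<j^{13}$. By Taylor's formula and \eqref{eq:xi}, for $0\le\theta\le1$,
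\[
\E(1+\theta\xi)^q\le1+Cq^2\theta^2/j\le(1+2Cq\theta^2/j)^{q/2}.
\]
Reveal the variables $\xi(i,z)$ one at a time. Just before $\xi(i,z)$ is revealed, the martingale is at least the coefficient $p_{\rho_i}(z-y)u_i(z)$ of $\xi(i,z)$. So the last display applies conditionally, and Minkowski's inequality in $L^{q/2}$ gives
\[
\|X_{i-1}\|_q^2\le\|X_i\|_q^2+\frac{Cq}j\sum_zp_{\rho_i}(z-y)^2\|u_i(z)\|_q^2\le a_i^2\Big(1+\frac C{\sqrt j\,\rho_i}\Big).
\]
Since $a_{i-1}^2\ge a_i^2(1+\alpha/\rho_i)$, we get $\|X_{i-1}\|_q\le a_{i-1}$ for large $K$.

Assume next that $\rho_i\ge j^{13}$, and let $\tau:=\lceil\rho_ij^{-10}\rceil$. By \eqref{eq:IH}, Lemma~\ref{lem:incr} applies. If $\tau>i-n$, it gives $\|X_n-X_i\|_q\le Cj^{-4}a_i$, and we are done. Otherwise, let $\Delta:=X_{i-\tau}-X_i$. By Taylor's formula and H\"older's inequality,
\begin{equation}\label{eq:taylor}
\Big|\E X_{i-\tau}^q-\E X_i^q-\binom q2\E[X_i^{q-2}\Delta^2]\Big|\le q^3\|\Delta\|_q^3\big(\|X_i\|_q+\|\Delta\|_q\big)^{q-3}.
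\end{equation}
Lemma~\ref{lem:incr} then yields
\[
\E X_{i-\tau}^q\le a_i^q\Big(1+C\frac{q^2}j\frac\tau{\rho_i}+Cq^3\Big(\frac\tau{\rho_i}\Big)^{3/2}\Big)\le a_i^q\Big(1+C\frac\tau{\rho_i}\Big).
\]
Since $a_{i-\tau}^q\ge a_i^q(1+K\tau/(\rho_i+1))$, we get $\|X_{i-\tau}\|_q\le a_{i-\tau}$ for large $K$. Repeating these moves brings us to time $n$.
\end{proof}

We now fix such a $K\ge5$. From here on, constants may depend on it.

\subsection{The cubic term}
Call $(l-\tau,l]$ a \emph{short interval} if $lj^{-10}\le\tau\le3lj^{-10}$. Any interval $(a,a']$ with $j^{40}\le a\le a'/2$ can be partitioned into short intervals.

\begin{lemma}\label{lem:sharp}
Let $x\in\Z^2$ and $\Phi_l:=\E U_l(x)^q$. For every short interval $(i-\tau,i]$ with $j^{40}\le i\le tj^{-5}$,
\[
\big|\Phi_{i-\tau}-e^{\Lambda(i-\tau,i)}\Phi_i\big|\le\frac\tau i\,\varphi(x)^q\min\Big\{j^{-2/5}b_i^q,\ j^{-7/10}\max_{i\le l\le j^2i}e^{\Lambda(i,l)}b_l^q\Big\}.
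\]
\end{lemma}
\begin{proof}
Put $B_l:=b_l\varphi(x)$, and then translate so that $x$ is the origin. Set
\[
d:=2\lfloor i/4\rfloor,\qquad\gamma:=\frac{q^2}{2j(i)},\qquad\delta_1:=j^{-1/2}\log j,\qquad\delta_2:=j^{-3/4}(\log j)^2,
\]
\[
D_l:=P_{l-d}u_l(0)-U_l(0),\qquad\Psi_l:=\E[U_l(0)^{q-1}D_l].
\]
In Steps 1--3 we consider any short interval $(l-\tau,l]$ with $i\le l\le j^2i$. We write $U=U_l(0)$, denote increments over the interval by $\Delta$, and normalize $B_l=1$ by homogeneity. Then $\|U\|_q\le1$, and Lemma~\ref{lem:reg} gives
\begin{equation}\label{eq:reg2}
\|P_ru_n(z)\|_q\le\Big(\frac{j^8l}{r+1}\Big)^\alpha e^{\alpha|z|/\sqrt{t+1}}\qquad(l/2\le n\le j^2l,\ r\le n).
\end{equation}

\emph{Step 1: local averages are close to $U$.} Let $lj^{-12}\le r\le l$, and let $|z|\le j\sqrt l/3$ have the parity of $l-r$. Follow the martingales $P_{r+n-l}u_n(z)$ and $U_n(0)$ from $n=\lfloor j^2l\rfloor$ down to $n=l$. At the starting time we compare them by \eqref{eq:smooth}. For each of them, the time range splits into $O(\log j)$ intervals on which the last bound of Lemma~\ref{lem:incr} applies. Hence
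\begin{equation}\label{eq:close}
\|P_ru_l(z)-U\|_q\le Ce^{\alpha|z|/\sqrt l}\Big(j^{-1/4}\log j+\frac{|z|}{j\sqrt l}\Big).
\end{equation}

Now choose $r$ uniformly among the integers of $[\tau j^{-2},\tau)$, and then $z$ with law $p_{l-r}$, independently of the environment. Let $\mathbf E$ be the average over $(r,z)$ alone. From now on $\E$ and $\|\cdot\|_q$ include this average. The variable $V:=P_ru_l(z)$ satisfies $\mathbf EV=U$. By \eqref{eq:reg2}, \eqref{eq:close} and the Gaussian tail of $z$,
\begin{equation}\label{eq:V}
\E V^q\le j^C,\qquad\|V-U\|_q+\|D_l\|_q\le Cj^{-1/4}\log j .
\end{equation}
A better bound holds after tilting by $U^q$. For $\theta>0$,
\[
\E[U^{q-1}|V-U|]=2\E[U^{q-1}(V-U)_+]\le2\theta+2(1+\theta)^{1-q}\,\E V^q,
\]
where we split according to whether $V\le(1+\theta)U$. If $\theta$ is a large multiple of $\delta_1$, the right side is at most $C\delta_1$. By H\"older's inequality, for any $W,W'\in L^q$,
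\begin{equation}\label{eq:holder}
\begin{aligned}
\E[U^{q-3}|V-U||WW'|]&\le\E[U^{q-1}|V-U|]^{\frac{q-3}{q-1}}\,\|V-U\|_q^{\frac2{q-1}}\,\|W\|_q\|W'\|_q\\
&\le C\delta_1\|W\|_q\|W'\|_q .
\end{aligned}
\end{equation}

\emph{Step 2: conditional covariances.} For $a\in\{0,d\}$, let $X^a_n:=P_{n-a}u_n(0)$ and $\chi_a:=\pi l\,p_{l-r-a}(z)$. By \eqref{eq:lclt},
\begin{equation}\label{eq:chi}
0\le\chi_a\le C,\qquad\mathbf E\chi_a=\pi l\,\mathbf E\,p_{2l-2r-a}(0)=\frac l{l-a/2}+O(j^{-10}).
\end{equation}
We claim that, with the error measured in $L^{q/2}$,
\begin{equation}\label{eq:bracket}
\E[\Delta U\,\Delta X^a\mid\G_l]=\frac\tau{l\,j(i)}\Big(\mathbf E[\chi_aV^2]+O\Big(\frac{\log j}j\Big)\Big).
\end{equation}
We apply Lemma~\ref{lem:second}(iii). By \eqref{eq:grad} and Lemma~\ref{lem:second}(i)--(ii), for each $r<\tau$,
\begin{gather*}
\sum_z\big|H_r(z)-g(\tau-1-r)p_{l-r}(z)p_{l-r-a}(z)\big|\,e^{|z|/\sqrt l}\le\frac C{jl}\sqrt{\frac\tau l},\\
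g(\tau-1-r)=\frac\pi{j(i)}+O\Big(\frac1{j\,j(i)}\log\frac{j\tau}{\tau-r}\Big).
\end{gather*}
We use Lemma~\ref{lem:second}(i) in the form $g\le C/j(i)$, so the factor $1/j$ in the first line may also be replaced by $1/j(i)$. By \eqref{eq:reg2}, the terms with $r<\tau j^{-2}$ contribute at most $Cj^{-2}\tau/(l\,j(i))$. For the other terms, $\|P_ru_l(z)\|_q^2\le4e^{|z|/\sqrt l}$. Summing over $r$ proves \eqref{eq:bracket}.

\emph{Step 3: increments of $\Phi$ and $\Psi$.} By Lemma~\ref{lem:incr}, $\|\Delta U\|_q+\|\Delta D\|_q\le C\sqrt{\tau/l}$. As in \eqref{eq:taylor}, the third-order Taylor remainders for $U^q$ and $U^{q-1}D$ are therefore $O(q^3(\tau/l)^{3/2})=O(j^{-3}\tau/l)$.

Write $V^2=U^2+2U(V-U)+(V-U)^2$ in \eqref{eq:bracket}. By \eqref{eq:V} and \eqref{eq:holder}, $\E[U^{q-2}(V-U)^2]\le C\delta_2$. So
\begin{equation}\label{eq:Phi}
\Phi_{l-\tau}-\Phi_l=\frac\tau l\Big(\frac{q(q-1)}{2j(i)}\big(\Phi_l+2\E[\chi_0U^{q-1}(V-U)]\big)+O(\delta_2)\Big).
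\end{equation}
The middle expectation is $O(\delta_1)$. When $l=i$, it equals $\Psi_i+O(j^{-10})$. Indeed, \eqref{eq:lclt} gives
\[
\pi i\,p_{i-r}(z)^2=p_{i-d-r}(z)+O\big(j^{-10}i^{-1}e^{-c|z|^2/i}\big),
\]
so that $\mathbf E[\chi_0V]=P_{i-d}u_i(0)+O(j^{-10})$ in $L^q$.

In the same way,
\[
\Psi_{l-\tau}-\Psi_l=(q-1)\E[U^{q-2}\Delta U\,\Delta D]+\binom{q-1}2\E[U^{q-3}D_l(\Delta U)^2]+O(j^{-3}\tau/l).
\]
Insert \eqref{eq:bracket} and replace $V^2$ by $U^2$. By \eqref{eq:holder} with $W'=U+V$, the replacement costs $O(q\delta_1j^{-1}\tau/l)$ in the first term and $O(\delta_1\|D_l\|_q\tau/l)$ in the second. Both are $O(\delta_2\tau/l)$. Using \eqref{eq:chi} and $|\Psi_l|\le\|D_l\|_q$, and restoring $B_l$, we arrive at
\begin{align}
\Phi_{l-\tau}&=\Big(1+\gamma\frac\tau l\Big)\Phi_l+O\Big(\delta_1\frac\tau lB_l^q\Big),\label{eq:Phi1}\\
\Psi_{l-\tau}&=\Big(1+\gamma\frac\tau l\Big)\Psi_l+\frac{q\tau}{j(i)}\Big(\frac1{l-d/2}-\frac1l\Big)\Phi_l+O\Big(\delta_2\frac\tau lB_l^q\Big).\label{eq:Psi}
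\end{align}
The first bound in the lemma follows from \eqref{eq:Phi1} with $l=i$.

\emph{Step 4: integration.} Put
\[
\theta_l:=\frac q{j(i)}\log\frac l{l-d/2},\qquad E_l:=\Psi_l-\theta_l\Phi_l .
\]
Since $\theta_l=O(j^{-1/2})$, equations \eqref{eq:Phi1} and \eqref{eq:Psi} give $E_{l-\tau}=(1+\gamma\tau/l)E_l+O(\delta_2B_l^q\tau/l)$. At $l=\lfloor j^2i\rfloor$ we have $|E_l|\le Cj^{-2}B_l^q$, by \eqref{eq:smooth}. Iterating over a partition of $(i,\lfloor j^2i\rfloor]$ into short intervals, we get
\[
\Big|\Psi_i-\frac q{j(i)}\Big(\log\frac43\Big)\Phi_i\Big|\le C\delta_2\log j\max_{i\le l\le j^2i}(l/i)^\gamma B_l^q .
\]
In this range $(l/i)^\gamma\le2e^{\Lambda(i,l)}$. Substituting in \eqref{eq:Phi} with $l=i$ and comparing with \eqref{eq:Lambda} gives the second bound, since $C\delta_2\log j\le j^{-7/10}$.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{prop:moment}}
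Part (c) follows from Lemma~\ref{lem:reg}, because $b_{n^+}=1$ for $n\ge t/2$.

Put $\tilde b_l:=e^{-\Lambda(l,t)}b_l^q$. We claim that
\begin{equation}\label{eq:btilde}
\tilde b_s\le j^C,\qquad\text{and}\qquad\tilde b_s\ge j^{-C}\ \text{ if }u_t\equiv1 .
\end{equation}
We have $b_{n^+}\le b_n\le j^{5\alpha}b_{n^+}$, and the integrand of $\Lambda$ is bounded. So $\tilde b_l$ changes by at most a factor $j^C$ when $l+1$ changes by at most a factor $j^{50}$. We may therefore assume that $s':=s\vee\lceil j^{40}\rceil\le tj^{-8}$, and prove the claim at $s'$.

Partition $(s',\lfloor tj^{-5}\rfloor]$ into short intervals $(i-\tau,i]$. Then $\sum\tau/i\le3j^{2/3}$, and $\tilde b_l\le2\tilde b_{i-\tau}$ on each interval. Taking the supremum over $x$ in Lemma~\ref{lem:sharp} gives
\[
\tilde b_{i-\tau}\le\tilde b_i+j^{-7/10}\frac\tau i\max_{i\le l\le j^2i}\tilde b_l .
\]
Since $\frac7{10}>\frac23$, the running maximum of $\tilde b$ grows by at most a constant factor along the partition. This proves the upper bound.

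If $u_t\equiv1$, then $b_l^q=\E U_l(0)^q$ by stationarity. The first bound of Lemma~\ref{lem:sharp} shows that $\max_{i\le l\le j^2i}\tilde b_l\le3\tilde b_i$ at partition points $i\le tj^{-7}$. At these points the second bound gives $\tilde b_{i-\tau}\ge(1-3j^{-7/10}\tau/i)\tilde b_i$. This completes the proof of \eqref{eq:btilde}, and (b) follows.

To prove (a), we replace the supremum in $\M_s^*$ by a sum. For $1\le r\le s$, choose $\rho$ so that $\rho+1$ is a power of two and $2\le\frac{r+1}{\rho+1}<4$. For $r=0$, take $\rho=0$. Jensen's inequality gives $(P_ru_s)^q\le P_{r-\rho}[(P_\rho u_s)^q]$. By \eqref{eq:lclt} and $\alpha_sq\le4K$,
\[
\M_s^*u_s(0)^q\le C\sum_{\rho}\Big(\frac{\rho+1}{s+1}\Big)^{\frac32\alpha_sq}\frac1{\rho+1}\sum_ze^{-\alpha_sq|z|/\sqrt{s+1}}\,(P_\rho u_s(z))^q,
\]
where $\rho+1\le s+1$ runs over powers of two. We have $\alpha_s\ge0.95\alpha$ and $s+1\le(t+1)/4$. So Lemma~\ref{lem:reg} bounds the expectation by
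\[
j^Cb_s^q\sum_\rho\Big(\frac{\rho+1}{s+1}\Big)^{(\frac32\alpha_s-\alpha)q-1}.
\]
The exponent is at least $0.4K-1\ge1$, so the sum is bounded. Now \eqref{eq:btilde} gives (a).\qed

\section{Proof of the lower bound}\label{sec:LB}
Define the truncated quantities
\[
\widetilde U_t(x):=\sum_{|y-x|\le j(t)\sqrt t}p_t(y-x)u_t(y),\qquad\widetilde Q_t:=e^{-\m_t}\max_{\B}\widetilde U_t\le Q_t .
\]
\begin{proposition}\label{prop:lower}
Let $t\le N$, $J:=j(t)\ge J_0$ and $j(s)\ge J+\frac14J^{2/3}$. Then
\[
\E[\widetilde Q_s\mid\G_t]\ge e^{-C\eta(J)}\widetilde Q_t,\qquad\E Q_s\ge e^{-C\eta(J)}\,\E Q_t .
\]
\end{proposition}

The second bound follows from the first. Indeed, $\E\max_\B U_t\ge1$, while
\[
\E\max_\B(U_t-\widetilde U_t)\le\sum_y\max_{x\in\B}p_t(y-x)\mathbf 1_{\{|y-x|>J\sqrt t\}}\le C\frac Nte^{-cJ^2}\le e^{-J}.
\]
For the first bound we may assume $j(s)\le2J$. The general case follows by iterating over times whose successive values of $j$ have ratios in $[\frac54,2]$.

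Put $D:=J^{1/3}\log J$, and let $C_*$ be a large constant, chosen at the end. In this section $t_k$ and $q_k$ have a new meaning. Choose times $t_1>s_1>t_2>\dots>t_n>s_n$, with $1\le n\le8J^{1/3}$, such that
\begin{gather*}
t_1=\lfloor te^{-C_*D}\rfloor,\qquad t_{k+1}=\lfloor s_kJ^{-30}\rfloor,\qquad s_n=\lceil J^{100}\rceil(s+1),\\
\ell_k:=j(s_k)-j(t_k)\in[\tfrac18J^{2/3},J^{2/3}].
\end{gather*}
This is possible for $J\ge J_0(C_*)$. The constants $C$ below do not depend on $C_*$. Put $q_k:=\sqrt{2j(t_k)}$ and $v_k:=\m_{s_k}-\m_{t_k}$. The gaps between the blocks $(s_k,t_k]$ cover $O(C_*D)$ scales, so
\begin{equation}\label{eq:vk}
\sum_kv_k\ge\m_s-\m_t-CC_*\eta(J).
\end{equation}

\subsection{One block}
Let $\Xi_k:=\{y\in2\lceil\sqrt{s_k}\rceil\Z^2:|y|\le\sqrt{t_k}\}$, so that $|\Xi_k|\asymp e^{\ell_k}$. Define
\begin{gather*}
Y_k(x):=\mathrm E_x\Big[\prod_{s_k<i\le t_k}(1+\xi(i,S_i));\ |S_i-x|\le J\sqrt i\text{ for }s_k\le i\le t_k\Big],\\
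\zeta_k(x):=q_k(\log Y_k(x)-v_k),\qquad W_k(x):=\sum_{y\in\Xi_k}e^{\zeta_k(x+y)} .
\end{gather*}

\begin{lemma}\label{lem:block}
There is $w\le CD$ such that, for all $k$ and both signs,
\[
\mathsf p_k^\pm:=\E\Big[\mathbf 1_{\{W_k(0)\le e^w\}}\sum_{y\in\Xi_k}e^{\zeta_k(y)}\mathbf 1_{\{\pm\zeta_k(y)\in[0,w]\}}\Big]\ge J^{-C}.
\]
\end{lemma}
\begin{proof}
We drop the index $k$ except on $s_k$ and $t_k$. In this proof, $u$ has terminal condition $u_{t_k}\equiv1$.

\emph{Step 1: the expected weight.} Let $\bar Y:=U_{s_k}(0)\ge Y:=Y(0)$. The maximal inequality for the walk, on dyadic time intervals, gives $\E[\bar Y-Y]\le e^{-cJ^2}$. For $p=(1+\lambda)q$ with $|\lambda|\le\frac14$, Proposition~\ref{prop:moment}(a) yields
\[
\E\bar Y^p-\E Y^p\le p\,\E[\bar Y^{2p-1}]^{1/2}\,\E[\bar Y-Y]^{1/2}\le\tfrac12\le\tfrac12\E\bar Y^p .
\]
By Proposition~\ref{prop:moment}(a)--(b) and Lemma~\ref{lem:theta}, the measure $\mu:=\E\sum_{y\in\Xi}e^{\zeta(y)}\delta_{\zeta(y)}$ therefore satisfies
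\[
\log\int e^{\lambda z}\mu(dz)=\lambda^2\ell+O(\log J+|\lambda|J^{1/3}).
\]
Take $\lambda=AJ^{-1/3}\sqrt{\log J}$ with a large constant $A$, and put $H:=\lambda^2\ell$. Then $|\log\int e^{\theta\lambda z}\mu(dz)-\theta^2H|\le H/4$ for $|\theta|\le2$. The measure $e^{\lambda z}\mu(dz)$ has total mass at least $e^{3H/4}$. By the cases $\theta=0$ and $\theta=2$, it gives mass at most $e^{H/4}$ to each of $\{z<0\}$ and $\{z>4H/\lambda\}$. Hence
\begin{equation}\label{eq:mu}
\mu([0,4H/\lambda])\ge e^{-4H}\ge J^{-C}.
\end{equation}
The same argument applies to $[-4H/\lambda,0]$. Note that $4H/\lambda\le D$.

\emph{Step 2: truncation.} Let $\nu:=J^{-1/3}$ and $q':=(1+\nu)q$. We show that $\E W(0)^{1+\nu}\le J^C$. This gives $\E[W(0);W(0)>e^w]\le J^Ce^{-\nu w}$, and the lemma then follows from \eqref{eq:mu} by taking $w$ to be a large multiple of $D$.

Choose $t_k=r_0>\dots>r_I=s_k$ with $4\le\frac{r_{i-1}+1}{r_i+1}\le64$, so that $I\le J$. Given $x\in\Xi$, partition $\Xi$ into the sets
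\[
\Xi^i:=\{y\in\Xi:2J\sqrt{r_i}<|y-x|\le2J\sqrt{r_{i-1}}\},\qquad1\le i\le I,
\]
where the lower constraint is omitted for $i=I$. Then $|\Xi^i|\le CJ^2r_i/s_k$. Given $\G_{r_i}$, the variable $Y(x)$ is independent of $(Y(y))_{y\in\Xi^i}$, because they depend on disjoint parts of the remaining environment. Put $F_i(y):=\E[Y(y)^q\mid\G_{r_i}]$. By Jensen's and H\"older's inequalities and stationarity,
\[
\E\Big[Y(x)^q\Big(\sum_{y\in\Xi^i}Y(y)^q\Big)^\nu\Big]\le\E\Big[F_i(x)\Big(\sum_{y\in\Xi^i}F_i(y)\Big)^\nu\Big]\le|\Xi^i|^\nu\,\E F_i(0)^{1+\nu}.
\]
By \eqref{eq:cond}, $F_i(0)\le J^Ce^{\Lambda_q(s_k,r_i)}\M_{r_i}u_{r_i}(0)^q$; for $i=I$ this is trivial. By Proposition~\ref{prop:moment}(a), $\E\,\M_{r_i}u_{r_i}(0)^{q'}\le J^Ce^{\Lambda_{q'}(r_i,t_k)}$. Summing over $x$ and $i$, and using the subadditivity of $a\mapsto a^\nu$, we get
\[
\E W(0)^{1+\nu}\le J^C\sum_{i=1}^I\exp\big((1+\nu)\Theta_q(s_k,r_i)+\Theta_{q'}(r_i,t_k)\big).
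\]
Each exponent is $O(1)$ by Lemma~\ref{lem:theta}.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{prop:lower}}
Condition on $\G_t$, and let $x_*$ maximize $\widetilde U_t$ on $\B$. Call \emph{roots} the points of $x_*+2\lceil J^{15}\sqrt{t_1}\rceil\Z^2$ that lie within distance $J^{-10}\sqrt t$ of $x_*$ and at distance more than $2\sqrt{t_1}$ from $\Z^2\setminus\B$. There are at least $e^{C_*D/2}$ roots. They form generation $0$ of a forest, in which a vertex $x$ of generation $k-1$ has the children $x+\Xi_k$.

All vertices lie in $\B\cap(x_*+2\Z^2)$. Distinct vertices of generation $k-1$ are at distance at least $J^{15}\sqrt{t_k}$. Hence the families $(Y_k(x+y))_{y\in\Xi_k}$, indexed by $k$ and by the vertices $x$ of generation $k-1$, are independent.

\emph{Step 1: a high line of descent.} Fix a root and give it weight $1$. Along a line of descent $x_0,x_1,\dots$, let $\Sigma_k:=\sum_{i\le k}\zeta_i(x_i)$. Define the weight of $x_k$ to be that of $x_{k-1}$ multiplied by
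\[
(\mathsf p_k^\pm)^{-1}e^{\zeta_k(x_k)}\,\mathbf 1_{\{\pm\zeta_k(x_k)\in[0,w],\ W_k(x_{k-1})\le e^w\}},
\]
with the sign $+$ if $\Sigma_{k-1}\le0$ and $-$ otherwise. A vertex of positive weight has $|\Sigma_i|\le w$ along its ancestry. So every weight is at most $e^wJ^{Cn}$.

The sum of the multipliers over the children of a vertex has conditional mean $1$ and is at most $J^Ce^w$. These sums are conditionally independent for different parents. Thus the total weight of generation $k$ is a martingale of mean $1$, and each of its increments has variance at most $e^{2w}J^{C(n+1)}\le e^{CD}$. By the Cauchy--Schwarz inequality, generation $n$ has positive weight with probability at least $e^{-CD}$.

Different roots give independent trees. So if $C_*$ is large, then with probability at least $1-1/J$ some line of descent has $|\Sigma_k|\le w$ for all $k\le n$. Since $q_k$ increases, summation by parts gives on this line
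\begin{equation}\label{eq:line}
\sum_k\big(\log Y_k(x_k)-v_k\big)=\sum_k\frac{\Sigma_k-\Sigma_{k-1}}{q_k}\ge-\frac w{q_1}\ge-C\eta(J).
\end{equation}

\emph{Step 2: crossing the gaps.} Let $\mathcal H$ be generated by $\G_t$ and the environment in the blocks. Conditioning on $\mathcal H$ replaces $1+\xi$ by $1$ in the gaps. By \eqref{eq:lclt},
\[
p_{m-a}(y-z)\ge(1-J^{-2})\,p_m(y)
\]
whenever $m\ge J^{100}$, $0\le a\le J^{-20}m$, $|y|\le J\sqrt m$, and $|z|\le J^{-9}\sqrt m$ has the parity of $a$.

Given a line of descent $x_0,\dots,x_n$, restrict the paths in $\widetilde U_s(x_n)$ to those that satisfy the constraint in each $Y_k(x_k)$ and $|S_t-x_*|\le J\sqrt t$. Apply the last display to the gaps $(s,s_n]$, $(t_{k+1},s_k]$ and $(t_1,t]$, with positions measured from $x_n$, $x_k$ and $x_*$ respectively. The sum over paths then factorizes. Since $\mathrm P_0(|S_s|\le j(s)\sqrt s)\ge1-J^{-2}$, we obtain
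\[
\E\big[\max_\B\widetilde U_s\mid\mathcal H\big]\ge\E[\widetilde U_s(x_n)\mid\mathcal H]\ge(1-J^{-2})^{n+2}\,\widetilde U_t(x_*)\prod_{k=1}^nY_k(x_k).
\]
Maximize over the lines of descent and take the expectation given $\G_t$. By \eqref{eq:line} and \eqref{eq:vk}, this proves the proposition.\qed

\section{Proofs of Theorems~\ref{thm:critical} and~\ref{thm:sub}}\label{sec:end}
\subsection{Below the critical window}
\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Take an admissible sequence with $t_0=N$, and put $\eta=\eta(j(N))$. Since $u_N\equiv1$ and $|\Gamma_0|\le C$, we have $Q_N=e^{-\m_N}$ and $\cN_0=(1+O(\eta))e^{-\m_N}$. By \eqref{eq:up3}, $\E(e^{\m_N}Q_0-1)_+\le C\eta$. By Proposition~\ref{prop:lower}, $\E[e^{\m_N}Q_0]\ge1-C\eta$. Hence $\E|e^{\m_N}Q_0-1|\le C\eta$. This is the claim, because $Q_0=e^{\mathfrak M_N-\m_0}$, $j(0)=J_N+\log N$ and $j(N)=J_N+O(1/N)$. In the subcritical case, $J_N=(\hat\beta^{-2}-1)\log N+O(1)$.
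\end{proof}

\subsection{Reduction to macroscopic times}
Assume \eqref{eq:window} from now on. We fix $J_0$ so large that also $J_0>j(N)$ for all large $N$, and we let constants depend on it.

\begin{proposition}\label{prop:reduce}
For large $N$, $\E Q_0\ge c$ and $\E Q_0^2\le C$. If $2J_0\le j(t)\le j(0)/2$, then
\[
\E|Q_0-Q_t|\le C\eta(j(t)).
\]
\end{proposition}
\begin{proof}
Take an admissible sequence with $j_0\in[J_0,J_0+1]$ and $t=t_{k+1}$ for some $k\ge1$.

\emph{Step 1: uniform bounds.} We apply Proposition~\ref{prop:moment}(c) with terminal time $t_0$ and $q=q_0$, after shifts of time. Suppose that a stationary field satisfies \eqref{eq:hyp} with constant $A$. After at most $t_0/2$ steps of \eqref{eq:she}, it satisfies the same bound with constant $4A$. For $r\le n$ this is (c), and for $r>n$ we use $\|P_ru_n(0)\|_q\le\|P_nu_n(0)\|_q$.

Since $N/t_0\le C$, the field $u_{t_0}$ satisfies \eqref{eq:hyp} with $A\le C$. As $|\Gamma_1|\le C$, part (a) gives $\E\cN_1^2\le C$. By \eqref{eq:up2}, $\E\cN_l^2+\E Q_{t_l}^2\le C$ for all $l\ge1$. Proposition~\ref{prop:lower} gives $\E Q_0\ge c\,\E Q_{t_0}\ge c$.

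\emph{Step 2: interpolation.} We now compare $\cN_k$ with a maximum. Fix $2\le i\le k<l$. Put $\alpha=\alpha_{t_i}$, $r_i:=\lfloor t_i\exp(-j_i^{1/3})\rfloor$ and $\theta_i:=1-q_{i-1}/q_i\asymp j_i^{-1/3}$. Define
\[
\psi(y):=e^{-\alpha\operatorname{dist}(y,\B)/\sqrt{t_i+1}},\qquad\mathcal S_i:=\sup_{r_i\le r\le t_i,\ y}\psi(y)P_ru_{t_i}(y).
\]
Let $x\in\B$, and abbreviate $\M=\M_{t_i}u_{t_i}(x)$ and $\M^*=\M^*_{t_i}u_{t_i}(x)$. In the supremum defining $\M$, the terms with $r\ge r_i$ are at most $\M^*\wedge\mathcal S_i$. The terms with $r<r_i$ are at most $\exp(-\alpha j_i^{1/3}/2)\M^*\le j_i^{-\theta_i}\M^*$. Thus $\M\le(\M^*)^{1-\theta_i}(\mathcal S_i+\M^*/j_i)^{\theta_i}$. Taking the $\ell^{q_i}(\Gamma_i)$ norm gives
\begin{equation}\label{eq:interp}
\cN_i\le(\cN_i^*)^{1-\theta_i}\big(e^{-\m_{t_i}}\mathcal S_i+\cN_i^*/j_i\big)^{\theta_i}\le(1-\theta_i+1/j_i)\,\cN_i^*+\theta_ie^{-\m_{t_i}}\mathcal S_i .
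\end{equation}

\emph{Step 3: the mean of $\mathcal S_i$.} Since $P_r=P_{r-r_i}P_{r_i}$, \eqref{eq:lclt} gives $\mathcal S_i\le(1+C\alpha)\sup\psi P_{r_i}u_{t_i}$. The field $u_{t_i}$ has the law of a conditional expectation of $u_{r_i}$, namely the one that averages over the last $t_i-r_i$ layers of the environment. By Jensen's inequality, $\E\sup\psi P_{r_i}u_{t_i}\le\E\sup\psi U_{r_i}$.

Write $\psi(y)=\int_0^\infty e^{-a}\mathbf 1\{\operatorname{dist}(y,\B)\le a\sqrt{t_i+1}/\alpha\}\,da$ and apply Lemma~\ref{lem:box}. As $t_i/N\le Ce^{-j_i}$, we get $\E\sup\psi U_{r_i}\le(1+C/j_i)\,\E\max_\B U_{r_i}$. Also $\m_{r_i}-\m_{t_i}\le Cj_i^{-1/6}$. By Proposition~\ref{prop:lower} and Step 1,
\begin{equation}\label{eq:S}
e^{-\m_{t_i}}\E\mathcal S_i\le(1+C\eta(j_i))\,\E Q_{r_i}\le\E Q_{t_l}+C\eta(j_i).
\end{equation}

\emph{Step 4: summation.} Multiply \eqref{eq:interp} by $q_i$ and take expectations. Using \eqref{eq:up1}, \eqref{eq:S} and $q_i-q_{i-1}\le Cj_i^{1/6}$, we obtain
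\[
q_i\,\E\cN_i\le q_{i-1}\,\E\cN_{i-1}+(q_i-q_{i-1})\,\E Q_{t_l}+C\log j_i .
\]
Sum over $2\le i\le k$. Since $k\le Cj_k^{1/3}$, this gives $\E\cN_k\le\E Q_{t_l}+C\eta(j_k)$. Together with \eqref{eq:up3}, it yields $\E|Q_{t_l}-\cN_k|\le C\eta(j_k)$. We apply this with $l=k+1$ and $l=L$.
\end{proof}

\subsection{Identification of the limit}
\begin{proof}[Proof of Theorem~\ref{thm:critical}]
\emph{Step 1: convergence of $Q_0$.} For $\varepsilon\in(0,1)$, let
\[
t(\varepsilon):=2\lfloor\varepsilon N/2\rfloor+N+1-2\lfloor N/2\rfloor .
\]
This shift matches the time convention of \cite{CSZ23}. The restrictions of $u_{t(\varepsilon)}$ to the even and the odd sites depend on disjoint parts of the environment. By \cite[Theorem~1.1]{CSZ23}, summed over the endpoint, the two measures
\[
\frac1N\sum_{y\text{ even}}u_{t(\varepsilon)}(y)\delta_{y/\sqrt N},\qquad\frac1N\sum_{y\text{ odd}}u_{t(\varepsilon)}(y)\delta_{y/\sqrt N}
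\]
converge in law, in the vague topology, to $\mathscr Z^1_{\varepsilon,1}(dy,\R^2)$ and $\mathscr Z^2_{\varepsilon,1}(dy,\R^2)$. The convergence is joint for finitely many $\varepsilon$. Here and in the next display, distant points are negligible by a first moment bound. With \eqref{eq:lclt} and the continuous mapping theorem, it follows that, jointly in small $\varepsilon$,
\[
Q_{t(\varepsilon)}\xrightarrow{\ \mathrm{law}\ }\mathscr Q_\varepsilon:=e^{-\m(\log\frac1\varepsilon+c_\vartheta)}\max_{i=1,2}\ \max_{[-1,1]^2}\mathscr U_\varepsilon^i,\qquad c_\vartheta:=\lim_{N\to\infty}j(N).
\]
By Proposition~\ref{prop:reduce} and Fatou's lemma, $\mathscr Q_\varepsilon$ is Cauchy in $L^1$ as $\varepsilon\downarrow0$. Let $\mathscr Q$ be its limit. The same proposition shows that $Q_0\to\mathscr Q$ in law. Since $\m'(v)\to0$, bounded shifts in the argument of $\m$ do not affect the limits. So the convergence statements hold with $\mathfrak M^\vartheta=\log\mathscr Q$, provided that $\mathscr Q>0$ almost surely.

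\emph{Step 2: the lower tail.} The law of $\mathscr Q$ depends only on $\vartheta$, so we may take the environment to be Gaussian. Then $\log Q_0$ is a convex function of finitely many independent Gaussian variables. Let $\mathsf F$ be the standard normal distribution function. By Ehrhard's inequality \cite{Ehr}, $\phi(y):=\mathsf F^{-1}(\Pbb(\log Q_0\le y))$ is concave.

The moment bounds in Proposition~\ref{prop:reduce}, with the Paley--Zygmund and Markov inequalities, give $y_0<y_1$ and $c>0$, independent of $N$, such that $\phi(y_0)\le\mathsf F^{-1}(1-c)$ and $\phi(y_1)\ge\mathsf F^{-1}(1-c/2)$. By concavity, $\phi(y)\le C-c'(y_0-y)$ for $y\le y_0$. Hence $\Pbb(\mathscr Q<e^{-y})\le Ce^{-cy^2}$ for $y>0$, and in particular $\mathscr Q>0$ almost surely.

\emph{Step 3: the limit is unbounded.} Suppose that $\mathscr Q\le A$ almost surely. Then $\E(Q_0-A)_+\to0$ by uniform integrability. Fix a small $\varepsilon$ and let $t=t(\varepsilon)$. Proposition~\ref{prop:lower} gives $\E[Q_0\mid\G_t]\ge c_\varepsilon\widetilde U_t(0)$ for some $c_\varepsilon>0$. By Jensen's inequality, $\E(c_\varepsilon\widetilde U_t(0)-A)_+\to0$.

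So the mass that $\mathscr Z^1_{\varepsilon,1}(\cdot,\R^2)$ gives to a ball of radius $\sqrt\varepsilon$ is bounded. By translation invariance and a covering, $\mathscr U:=\mathscr U^1_\varepsilon(0)$ is bounded as well. But $\E\mathscr U^2>1$, and \cite[Theorem~1.5]{CSZ23b} gives $\E\mathscr U^h\ge(\E\mathscr U^2)^{h(h-1)/2}$ for every integer $h\ge3$. This is a contradiction.
\end{proof}

\end{document}
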